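\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Navier-Stokes equation from a deterministic lattice gas]
{A deterministic reversible lattice gas for the incompressible Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional incompressible Navier-Stokes equation from a deterministic, invertible, translation invariant cellular automaton with finitely many states per site. Neither the rule nor the density is scaled, and only the initial configuration is random. For every initial velocity field of finite energy and on every time interval, the rescaled momentum is close to a Leray solution, with probability exponentially close to one. The viscosity is a positive definite tensor given by a cell problem. No ergodic hypothesis is made.
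\end{abstract}

\maketitle

\section{Introduction}

The equations of a viscous fluid are irreversible, while the laws which govern its particles are deterministic and reversible. For Newtonian particles at a fixed density, no derivation of the former from the latter is known (see the survey \cite{ps}). Lattice gas automata \cite{hpp,fhp,dlf} pose the same question in a discrete setting. There too, the usual passage to the Navier-Stokes equation rests on an unproved assumption of local equilibrium.

The known derivations either add noise or dilute the gas. For stochastic lattice gases, Esposito, Marra and Yau \cite{emy} obtained smooth solutions, and Quastel and Yau \cite{qy} global weak solutions. Beltr\'an and Landim \cite{bl}, whose article is our starting point, simplified the incompressible limit by letting the range and the asymmetry of the jumps depend on the scaling parameter. Van Meurs, Tsunoda and Xu \cite{mtx1,mtx2} carried this approach to local jumps and to the standard equation in all dimensions $d\ge2$. Without noise, Deng, Hani and Ma \cite{dhm} derived smooth solutions from hard spheres through the Boltzmann equation, in a limit where the volume fraction vanishes.

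Here we do without both noise and dilution. We exhibit one deterministic, invertible automaton on $\bb Z^3$ which conserves mass and momentum. We prove that a perturbation of equilibrium of size $N^{-1}$, varying on the length scale $N$, evolves on the time scale $N^2$ according to
\begin{equation}\label{ns}
\partial_t u+\frac{1-2\rho}{3}\,u\cdot\nabla u+\nabla p=\operatorname{div}(D\nabla u),\qquad \operatorname{div}u=0 .
\end{equation}
The density $\rho\in(0,1)$ is fixed, and $D=D(\rho)$ is a constant positive definite tensor. The result is global in time and includes the energy inequality. To our knowledge, it is the first derivation of the Navier-Stokes equation from a fixed deterministic reversible dynamics at fixed density.

Informally, the model is the three-dimensional gas of \cite{dlf}, with binary collisions and with exchanges between neighboring sites. It is crossed by beams of fast free particles, which we call catalysts. A collision or an exchange takes place exactly when the two catalysts attached to it meet at its site. Auxiliary bits have long been used in place of coins in simulations \cite{tm}. They do not, however, reproduce a stochastic lattice gas: a space-time cube of side $L$ contains of the order of $L^4$ possible collisions, and its whole history is determined by $O(L^3)$ bits. Every catalyst is used again at every time step.

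The model has limitations. It is not Hamiltonian. The gas does not act back on the catalysts, and the proof needs them to be faster than the gas and the lattice to be infinite. In particular the original rules of \cite{fhp,dlf} are not covered. As in \cite{emy,qy}, the viscosity is not explicit, and we do not claim that it is isotropic. Earlier deterministic models which are diffusive at fixed density also contain an autonomous part: fixed scatterers in \cite{bs,le}, chaotic maps in \cite{bk,clo}. Those works obtain scalar diffusion laws.

The proof starts from two observations. On tilted space-like surfaces which contain the world lines of the catalysts, the gas is a Markov chain. The noise of this chain is degenerate, since on each plane it is a matrix of rank one, but it has small bias in the sense of \cite{nn}. This makes its Dirichlet form comparable to that of independent coins. Next, in dimension three the total relative entropy is of order $N$, so that the entropy produced in one step in the \emph{whole space} is on average of order $N^{-1}$. Global Hellinger estimates can therefore replace the localization to boxes and the spectral gap used for stochastic gases.

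These estimates show that the $N^{-2}$ correction to local equilibrium has limit points, and that they solve a linear cell problem. An energy identity for this problem gives uniqueness, the positivity of $D$ and the constant in the energy inequality. The expansion by degree and the use of transience go back to \cite{ly,svy}. Flows are used as in \cite{jm}, and sound waves are removed by dispersion, as in \cite{dg}.

Section \ref{sec2} defines the model and states the result. Section \ref{sec3} introduces the Markov chain and the cell problem, and Section \ref{sec4} contains the entropy estimates. The main theorem is proved in Section \ref{sec5}. The energy identity is established in Section \ref{sec6}, and two concentration estimates in Section \ref{sec7}.

\section{Notation and Results}\label{sec2}

There are $24$ \emph{species} of particles. Their velocities are the twelve vectors $\pm e_k\pm e_l$, $1\le k<l\le3$, and the six vectors $\pm e_k$, each of the latter taken twice. Each species has two \emph{channels}, called first and second. Denote the $48$ channels by $i$ and their velocities by $v_i$, and let $\bs v_i=(1,v_i)$. The odd moments of the velocities vanish, and for $u\in\bb R^3$ and every traceless $3\times3$ matrix $\mf a$,
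\begin{equation}\label{mom}
\sum_i v_i\otimes v_i=24\,\mathrm{Id},\qquad \sum_i (v_i\cdot\mf a v_i)(v_i\cdot u)^2=16\,u\cdot \mf a u .
\end{equation}
A configuration of the gas is a family $\eta(x,i)\in\{0,1\}$, $x\in\bb Z^3$. There are two kinds of moves at a site $x$.

A \emph{collision} is specified by four distinct channels with $v_{i_1}+v_{i_2}=v_{i_3}+v_{i_4}$. It interchanges the patterns $1100$ and $0011$ of these channels at $x$, and leaves the other patterns unchanged.

An \emph{exchange} is specified by a species and a vector $z\in\{0,e_1,e_2,e_3\}$. It interchanges the contents of the first channel of the species at $x$ and of its second channel at $x+z$.

Enumerate all types of moves as $j=0,\dots,m-1$, and set $c=m+2$. Each move is an involution which conserves mass and momentum. Moves of the same type at different sites act on disjoint sets of variables. Every site also carries $2m$ bits $a_j(x),b_j(x)$, the occupation variables of the catalysts. One time step consists of the following operations.
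\begin{enumerate}
\item For $j=0,\dots,m-1$, in this order, perform the move of type $j$ at all sites $x$ such that $a_j(x)b_j(x)=1$.
\item Translate $\eta(\cdot,i)$ by $v_i$, each $a_j$ by $ce_1$, and each $b_j$ by $ce_1+e_2$.
\end{enumerate}
This map is a cellular automaton, and so is its inverse. We write $\eta_n$ for the gas after $n$ steps.

\subsection{The invariant states}
Fix $\rho\in(0,1)$ and let $\chi=\rho(1-\rho)$, $\bar\eta=\eta-\rho$. For $\bs\lambda\in\bb R^4$, let $\nu_{\bs\lambda}$ be the product measure with
\[
\nu_{\bs\lambda}\{\eta(x,i)=1\}=\frac{\rho e^{\bs\lambda\cdot\bs v_i}}{1-\rho+\rho e^{\bs\lambda\cdot\bs v_i}},
\]
and let $\nu=\nu_{\bs0}$. As a chemical potential, a vector $u\in\bb R^3$ stands for $(0,u)$. Let $\pi$ be the law under which the bits $a_j(x),b_j(x)$ are independent and uniform. The moves and the translations preserve $\nu_{\bs\lambda}$, so that $\nu_{\bs\lambda}\otimes\pi$ is invariant. We call $\nu\otimes\pi$ the equilibrium.

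\subsection{Incompressible limit}
Let $\e=N^{-1}$, and let $L^2_\sigma$ be the space of divergence free fields in $L^2(\bb R^3;\bb R^3)$. A sequence of \emph{local Gibbs states with profile} $u\in L^2_\sigma$ is a sequence of product measures with chemical potential $\e\lambda^N(x)\in\bb R^3$ at $x$, where $\lambda^N$ vanishes for $|x|>N^2$, $\e\max|\lambda^N|\to0$, and $\lambda^N(\lfloor N\,\cdot\rfloor)\to u$ in $L^2$. Such sequences exist for every $u$. The empirical velocity field is
\[
\<u^N_t,F\>=\frac{\e^2}{24\chi}\sum_{x,i}F(\e x)\cdot v_i\;\eta_{\lfloor tN^2\rfloor}(x,i).
\]

We write $\nabla F$ for the matrix such that $(\nabla F)z=(z\cdot\nabla)F$. Let $D$ be a bilinear form on traceless matrices. A \emph{Leray solution} of \eqref{ns} on $[0,T]$ with datum $u_0$ is a weakly continuous path $u:[0,T]\to L^2_\sigma$, with $u(0)=u_0$ and $\nabla u\in L^2([0,T]\times\bb R^3)$, such that
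\begin{equation}\label{weak}
\int_0^T\!\!\int\Big\{u\cdot\partial_tF+\frac{1-2\rho}3\,u\cdot(\nabla F)u-D(\nabla F,\nabla u)\Big\}=0
\end{equation}
for all divergence free $F\in C_c^\infty((0,T)\times\bb R^3;\bb R^3)$, and
\begin{equation}\label{energy}
\frac12\|u(t)\|_2^2+\int_0^t\!\!\int D(\nabla u,\nabla u)\le\frac12\|u_0\|_2^2,\qquad 0\le t\le T.
\end{equation}
For $\rho\ne1/2$, multiplying $u$ by $(1-2\rho)/3$ normalizes the nonlinear term.

\subsection{Statement of the result}

\begin{theorem}\label{main}
For each $\rho\in(0,1)$ there is a bilinear form $D$, with $D(\mf a,\mf a)>0$ for all traceless $\mf a\neq0$, which has the following property. Let $u_0\in L^2_\sigma$, let $\mu^N$ be local Gibbs states with profile $u_0$, and start the automaton from $\bb P_N=\mu^N\otimes\pi$. Fix $T,\delta>0$ and finitely many divergence free fields $F_q\in C_c^\infty(\bb R^3;\bb R^3)$. Let $E_N$ be the event that no Leray solution $u$ with datum $u_0$ satisfies
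\[
\max_q\sup_{0\le t\le T}\big|\<u^N_t,F_q\>-\<u(t),F_q\>\big|\le\delta .
\]
Then $\limsup_{N\to\infty}N^{-1}\log\bb P_N[E_N]<0$.
\end{theorem}

Denote relative entropy by $H$, and by $\mu^N_t$ the law of $\eta_{\lfloor tN^2\rfloor}$ under $\bb P_N$.

\begin{corollary}\label{cor}
Assume that there is only one Leray solution $u$ on $[0,T]$ with datum $u_0$. Then $\<u^N_t,F\>\to\<u(t),F\>$ in probability, uniformly on $[0,T]$, for every divergence free $F\in C_c^\infty$. This also holds in $\mu^N$-probability for $\pi$-almost every fixed configuration of catalysts. If moreover \eqref{energy} is an equality at time $t$, and $\nu^N_t$ are local Gibbs states with profile $u(t)$, then $H(\mu^N_t|\nu^N_t)=o(N)$.
\end{corollary}

By the classical weak-strong uniqueness argument, these assumptions hold as long as a strong solution exists. The entropy between local Gibbs states with different profiles is of order $N$.

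\section{A Markov chain on space-like surfaces}\label{sec3}

\subsection{Wires and levels}
We follow each channel along its free motion. The \emph{wire} $w=(y,i)$ is the channel $i$ at the site $y+nv_i$ at time $n$, for all $n\in\bb Z$, and we write $v_w=v_i$. In these coordinates streaming does nothing. A space-time point $\gamma=(n,x)\in\bb Z^4$ acts on wires by $\gamma(y,i)=(y+x-nv_i,i)$, and on functions by $\tau_\gamma\eta_w=\eta_{\gamma w}$. Let
\[
k(\gamma)=cn-x_1,\qquad \Gamma_k=\{\gamma:k(\gamma)=k\}.
\]
The group $\Gamma=\Gamma_0$ is identified with $\bb Z^3$ through the basis $(1,ce_1)$, $(0,e_2)$, $(0,e_3)$. It acts freely on wires, with finitely many orbits.

The \emph{gate} $(\gamma,j)$ is the move of type $j$ at $\gamma$, seen as a map on two or four wires. Its \emph{level} is $mk(\gamma)+(m+1)j$. The level determines $j$ and $k(\gamma)$.

Let $k_n$ be the value of $k$ at the point occupied by a given wire at time $n$, so that $c-1\le k_{n+1}-k_n\le c+1$. A gate of type $j$ which acts on this wire at time $n$ has level $mk_n+(m+1)j$ or $mk_n+(m+1)j+m$. These levels increase strictly with $j$, and
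\begin{equation}\label{lev}
\text{the gates acting on the wire at time $n$ have levels in }[mk_n,mk_{n+1}).
\end{equation}
Hence, if two gates share a wire, the earlier one has the smaller level. The evolution can thus be computed level by level, and the gates of one level act on disjoint wires.

In terms of the initial catalysts, the gate $((n,x),j)$ with $cn-x_1=k$ is performed if and only if
\begin{equation}\label{trig}
a_j(-k,x_2,x_3)\;b_j(-k,x_2-n,x_3)=1 .
\end{equation}
Different levels therefore read disjoint sets of bits. Denote by $\omega_s$ the bits read at level $s$, and by $T_{\omega_s}$ the resulting involution. Let $P_sf=E_\pi[f\circ T_{\omega_s}]$. Let $\Pi_s$ be the operator defined in the same way when each gate of level $s$ is performed according to its own fair coin. It is an orthogonal projection in $L^2(\nu)$.

\begin{lemma}\label{bias}
The operators $P_s$ and $\Pi_s$ are self-adjoint and commute, and $\Pi_s\le P_s\le(1+\Pi_s)/2$. The same holds if some gates are deleted.
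\end{lemma}

\begin{proof}
The gates of level $s$ are commuting involutions. Consider the functions which are odd under the gates of a finite set $B$ and even under the others. If $B$ is empty, both operators are the identity on them. Otherwise $\Pi_s=0$, and $P_s$ is the multiplication by $E_\pi[(-1)^{B(a,b)}]$, where $B(a,b)$ is the sum over $B$ of the products \eqref{trig}. Distinct gates give distinct products, so that this is a non-zero bilinear form modulo $2$. Averaging first over $a$ shows that the expectation equals $2^{-\operatorname{rank}}\le1/2$.
\end{proof}

Call \emph{bond} a pair of wires which are interchanged by an exchange. The wires of one species and their bonds form the diamond lattice, with vertices $\bb Z^3\times\{1,2\}$, which is connected. Each bond carries one gate per time step, and hence one with level in $[0,m(c+1))$.

\subsection{Local functions}
Let $\mc C$ be the space of local functions with $\nu$-mean zero. The monomials $\xi_A=\prod_{w\in A}\chi^{-1/2}\bar\eta_w$, for $A$ finite and non-empty, form an orthonormal basis. The degree of $\xi_A$ is $|A|$. A \emph{functional} $\Psi$ is a linear form on $\mc C$, and we identify it with its coefficients $\Psi(A)=\Psi(\xi_A)$. Define
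\[
\mc L_{\bs\lambda}(\phi)=\partial_\theta E_{\nu_{\theta\bs\lambda}}[\phi]\big|_{\theta=0},\qquad
\mc Q_{\bs\lambda}(\phi)=\tfrac12\,\partial^2_\theta E_{\nu_{\theta\bs\lambda}}[\phi]\big|_{\theta=0},
\]
\[
\mc G=\bigcap_{\bs\lambda}\ker\mc L_{\bs\lambda},\qquad \mc R=\sum_{s\in\bb Z}(1-\Pi_s)\,\mc C .
\]
The functionals $\mc L_{\bs\lambda}$ and $\mc Q_{\bs\lambda}$ are invariant under gates and translations. They vanish on $\mc R$, so that $\mc R\subset\mc G$. A local function which is odd under some gate belongs to $\mc R$. The components of $\bs I=\sum_i\bs v_i\bar\eta_{(0,i)}$ span a complement of $\mc G$ in $\mc C$.

\begin{lemma}\label{alg}
{\rm(a)} If $A$ and $A'$ contain the same number of wires of each species, then $\xi_A-\xi_{A'}\in\mc R$.

{\rm(b)} A functional supported on singletons which vanishes on $\mc R$ is of the form $\mc L_{\bs\lambda}$.

{\rm(c)} Modulo $\mc R$, every $\phi\in\mc G$ is a combination of monomials of degree at least $2$.
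\end{lemma}

\begin{proof}
Part (a) follows from the connectedness of the diamond lattice. In (b), the coefficient $\Psi(\{w\})$ depends only on the species, by (a). For a collision, the part of degree one of $\mathbf 1_{1100}-\mathbf 1_{0011}$ is $\chi(\bar\eta_1+\bar\eta_2-\bar\eta_3-\bar\eta_4)$. Thus the coefficient is a function $f$ of the velocity which is additively conserved in collisions. Head-on collisions show that its even part is constant. The identity $(e+e')+(-e)=(e'-e)+e$, for orthogonal unit lattice vectors $e,e'$, and the one with $e,e'$ interchanged, show that its odd part is linear. By (b) and duality, the parts of degree one of $\mc R$ and of $\mc G$ coincide. This is (c).
\end{proof}

Let $\mc H$ be the Hilbert space of $\Gamma$-invariant functionals with $\|\Theta\|^2=\sum_{A \bmod\Gamma}\Theta(A)^2<\infty$. For $\phi\in\mc C$, let $[\phi]\in\mc H$ be the family of coefficients of $\sum_{\gamma\in\Gamma}\tau_\gamma\phi$. These elements are dense, $\<\Theta,[\phi]\>=\Theta(\phi)$, and $\<[\phi],[\phi']\>=\sum_{\gamma\in\Gamma}E_\nu[\phi\,\tau_\gamma\phi']$. The operators $P_s,\Pi_s$ act on functionals by duality. Averaging over large boxes shows that Lemma \ref{bias} holds in $\mc H$.

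At an exchange level, $\Pi_s$ preserves the degree. Let $\Theta_\ell$ be a $\Gamma$-invariant functional supported on sets of size $\ell$. Let $\mc E_\ell$ be the sum of $\|(1-\Pi_s)\Theta_\ell\|^2$ over the exchange levels in $[0,m(c+1))$. Denote by $A^{\mf b}$ the image of $A$ under the transposition of a bond $\mf b$. For every wire $w$,
\begin{equation}\label{dir}
\sum_{A\ni w}\sum_{\mf b}\{\Theta_\ell(A^{\mf b})-\Theta_\ell(A)\}^2\le4\ell^2\mc E_\ell .
\end{equation}
Indeed, for a bond of level $s$ we may replace $\Theta_\ell$ by $(1-\Pi_s)\Theta_\ell$. At most $\ell$ bonds of this level meet $A$, and at most $\ell$ translates of $A$ contain $w$.

\subsection{The cell problem}
Let $\mf a$ be a traceless matrix. A sequence of functionals $(\Psi_s)_{s\in\bb Z}$ \emph{solves the cell problem with gradient} $\mf a$ if
\begin{enumerate}
\item[(C1)] $\Psi_{s+1}=P_s\Psi_s$;
\item[(C2)] $\Psi_{s+mk(\gamma)}(\tau_\gamma\phi)=\Psi_s(\phi)+\mc L_{\mf ax}(\phi)$ for all $\gamma=(n,x)$ and $\phi\in\mc C$;
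\item[(C3)] $\beta_s:=(1-\Pi_s)\Psi_s$ belongs to $\mc H$;
\item[(C4)] $\lim_{w\to\infty}\Psi_0(A\cup\{w\})=0$ for every non-empty $A$.
\end{enumerate}
By (C1) and (C3), $\Psi_{s+1}-\Psi_s=(P_s-1)\beta_s\in\mc H$. Hence $(1-\Pi_s)\Psi_0\in\mc H$ for all $s$.

For an exchange type $j$, let $v^j$ be its velocity and $z^j$ its displacement. The gate $(0,j)$ has level $s_j=(m+1)j$. If $w,w'$ are its first and second wires, let $\psi_j=(\eta_{w'}-\eta_w)/2\in\mc R$. Sums over $j$ will run over exchange types. For traceless $\mf a'$, the current $W_{\mf a'}=\sum_i(v_i\cdot\mf a'v_i)\bar\eta_{(0,i)}$ belongs to $\mc G$, by \eqref{mom}. Given a solution with gradient $\mf a$, set
\begin{equation}\label{visc}
\begin{split}
24\chi\,D(\mf a',\mf a)={}&-\Psi_0(W_{\mf a'})-\sum_j(v^j\cdot\mf a'z^j)\,(\Psi_{s_j+1}-\Psi_{s_j})(\psi_j)\\
&-\frac\chi2\sum_i(v_i\cdot\mf a'v_i)(v_i\cdot\mf av_i).
\end{split}
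\end{equation}

\begin{proposition}\label{cell}
Two solutions with the same gradient agree on $\mc G$. Every solution satisfies
\begin{equation}\label{fd}
24\chi\,D(\mf a,\mf a)=\frac12\sum_{s=0}^{m-1}\<\beta_s,(1-P_s^2)\beta_s\>,
\end{equation}
and this quantity is positive if $\mf a\neq0$.
\end{proposition}

The proof is given in Section \ref{sec6}. We show in Subsection \ref{ss53} that a solution exists for every traceless $\mf a$. Then $\beta_s=\beta_s(\mf a)$ is linear in $\mf a$, and \eqref{visc} defines the bilinear form of Theorem \ref{main}.

\section{Entropy production}\label{sec4}

Call a sequence of events $E_N$ \emph{admissible} if $\log\bb P_N[E_N]=o(N)$. The index $N$ may run along a subsequence. Fix such events, let $\bb Q_N=\bb P_N[\,\cdot\,|E_N]$, and denote by $\bb E$ the expectation under $\bb Q_N$. Because our estimates hold for all such conditionings, bounds on expectations will be enough.

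We say that an estimate holds \emph{with overwhelming probability} (w.o.p.) if, for every $K$, its constant can be chosen so that it fails with equilibrium probability at most $e^{-KN}$ for large $N$. For instance, Hoeffding's inequality, applied to finitely many independent families, gives for $\phi\in\mc C$ and deterministic $G_\gamma$
\begin{equation}\label{hoef}
\Big|\sum_{\gamma\in\Gamma_k}G_\gamma\tau_\gamma\phi\Big|\le C\Big(N\sum_{\gamma\in\Gamma_k} G_\gamma^2\Big)^{1/2}\quad\text{w.o.p.}
\end{equation}
The same holds for sums over sites at a fixed time. The density of $\bb Q_N$ with respect to equilibrium has $L^2$ norm at most $e^{C_0N}$. This bound passes to images under measure preserving maps and to marginals. By the Schwarz inequality, the exceptional events have exponentially small probability under all these laws. The random variables below are polynomially bounded, so we discard the exceptional events without further mention.

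Fix a \emph{horizon} $T_*>0$, and delete all gates except those with $0\le n<\lfloor T_*N^2\rfloor$ and $|x|\le N^3$. Up to the horizon, this changes nothing in the region $|x|\le N^3/2$. Let $\zeta_s$ be the configuration of the wires after the remaining gates of level smaller than $s$, so that $\zeta_{s+1}=T_{\omega_s}\zeta_s$. For $\phi\in\mc C$ write
\[
\phi[s,\gamma]=(\tau_\gamma\phi)(\zeta_{s+mk(\gamma)}).
\]
By \eqref{lev}, $\bar\eta_n(x,i)=\bar\eta_{(0,i)}[0,(n,x)]$. More generally, $\phi[s,\gamma]$ is a function of the history of the gas within a bounded distance of $\gamma$.

A \emph{weight} is a uniformly bounded sequence of functions $G=G^N$ on $\bb Z^4$ supported in $\{N^{4/5}\le n\le T'N^2,\ |x|\le CN\}$, for some $T'<T_*$. It is \emph{smooth} if $G_\gamma=G(\e^2n,\e x)$ with $G\in C_c^\infty((0,T_*)\times\bb R^3)$. No gate near the support of a weight has been deleted. Let
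\[
M_s(\phi;G)=\e^3\sum_{\gamma\in\bb Z^4}G_\gamma\,\bb E\,\phi[s,\gamma],\qquad \|G\|_N^2=\e^5\sum_\gamma G_\gamma^2 .
\]
Thus $M_s$ is $N^2$ times a space-time average. It does not depend on the horizon.

\subsection{The entropy balance}
Let $H_s$ be the entropy of the law of $\zeta_s$ with respect to $\nu$. Let $\kappa_s$ be the entropy of the law of $(\zeta_s,\omega_s)$ with respect to $\mathrm{law}(\zeta_s)\otimes\pi$. Let $\sigma_s$ be that of $(\zeta_{s+1},\omega_s)$ with respect to $\mathrm{law}(\zeta_{s+1})\otimes\pi$. All laws are taken under $\bb Q_N$. The map $(\zeta,\omega)\mapsto(T_\omega\zeta,\omega)$ is a bijection which preserves $\nu\otimes\pi$. Therefore $H_s+\kappa_s=H_{s+1}+\sigma_s$.

Under $\bb P_N$, the variables $\eta_0$ and $\omega_s$, $s\in\bb Z$, are independent. The chain rule and convexity give $\sum_s\kappa_s\le H(\bb Q_N|\bb P_N)=o(N)$. Under $\bb P_N$, the variable $\log(d\mu^N/d\nu)$ has mean $12\chi N\|u_0\|_2^2+o(N)$ and is sub-Gaussian at scale $\sqrt N$. Its mean under $\bb Q_N$ is thus the same up to $o(N)$. Writing $H_\infty$ for the entropy after the last gate, we obtain
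\begin{equation}\label{bal}
\e\sum_s\kappa_s=o(1),\qquad \e H_\infty+\e\sum_s\sigma_s\le12\chi\|u_0\|_2^2+o(1).
\end{equation}

\begin{lemma}\label{dv}
Fix $s$, finitely many $\phi^q\in\mc C$ and weights $G^q$. For $k\in\bb Z$, let $l=s+mk$, $X=\sum_q\sum_{\gamma\in\Gamma_k}G^q_\gamma\tau_\gamma\phi^q$ and $\mc V_k=E_\nu[X(1-P_l^2)X]$. Uniformly in $k$,
\begin{align}
\e^2\,\bb E[X(\zeta_{l+1})-P_lX(\zeta_l)]&\le\kappa_l+\tfrac12\e^4\mc V_k+CN^{-5/4},\label{fw}\\
\e^2\,\bb E[X(\zeta_l)-P_lX(\zeta_{l+1})]&\le\sigma_l+\tfrac12\e^4\mc V_k+CN^{-5/4}.\label{bw}
\end{align}
\end{lemma}

\begin{proof}
Let $Y(\zeta,\omega)=\e^2\{X(T_\omega\zeta)-P_lX(\zeta)\}$. Since $T_\omega$ is an involution, the left hand sides are $\bb EY(\zeta_l,\omega_l)$ and $\bb EY(\zeta_{l+1},\omega_l)$, and the two proofs are the same. By \eqref{hoef}, $|Y|\le C$ w.o.p. Apply the entropy inequality to $Y\mathbf 1\{|Y|\le C\}$. If $\tilde E$ denotes expectation under $\mathrm{law}(\zeta_l)\otimes\pi$, we get, up to exponentially small terms,
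\[
\bb EY\le\kappa_l+\tilde EY+\tfrac12\tilde EY^2+C\tilde E|Y|^3 .
\]
Here $\tilde EY=0$. Since $\mc V_k=O(N^3)$, Lemma \ref{var} gives $\tilde EY^2=\e^4\mc V_k+O(N^{-5/4})$ and $\tilde E|Y|^3=O(N^{-3/2})$.
\end{proof}

Only $O(N^2)$ values of $k$ contribute. The error terms therefore vanish when we multiply by $\e$ and sum over $k$. We always have $\e^5\sum_k\mc V_k\le C\sum_q\|G^q\|_N^2$, and for smooth weights
\begin{equation}\label{vlim}
\e^5\sum_k\mc V_k\longrightarrow\sum_{q,q'}\<[\phi^q],(1-P_s^2)[\phi^{q'}]\>\iint G^qG^{q'} .
\end{equation}

\begin{corollary}\label{c1}
Let $\phi\in\mc C$, let $G$ be a weight, and fix $s,s'$.

{\rm(a)} $M_{s+1}(\phi;G)-M_s(P_s\phi;G)\to0$.

{\rm(b)} $\limsup|M_s((1-\Pi_s)\phi;G)|\le C_\phi\limsup\|G\|_N$. For smooth $G$ one may take $C_\phi=C\|[\phi]\|$, with $C$ independent of $\phi$.

{\rm(c)} A bound $C_\phi\limsup\|G\|_N$ also holds for $M_s(\phi;G)-M_{s'}(\phi;G)$, and for $M_s(\phi;G)$ if $\phi\in\mc R$.
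\end{corollary}

\begin{proof}
For (a), apply \eqref{fw} to $\pm\theta G$, use \eqref{bal}, and let $N\to\infty$ and then $\theta\to0$. For (b), Lemma \ref{bias} provides $\phi'\in\mc C$ with $(1-P_s^2)\phi'=(1-\Pi_s)\phi$ and $\|[\phi']\|\le\frac43\|[\phi]\|$. By (a), the quantity to be estimated is $M_s(\phi';G)-M_{s+1}(P_s\phi';G)+o(1)$. Apply \eqref{bw} to $\pm\theta G$ and optimize over $\theta$. Part (c) follows from (a) and (b), because $1-P_s=(1-\Pi_s)(1-P_s)$.
\end{proof}

\subsection{Replacement estimates}
The next lemma applies to functions whose range grows with $N$. Let $\varrho_l=\sum_{|l'-l|\le r}(\kappa_{l'}+\sigma_{l'})$, where $r$ is a fixed constant, as large as needed. By \eqref{bal}, $\sum_l\varrho_l\le CN$.

\begin{lemma}\label{hel}
Let $|l'-l|\le r$. Let $X$ be a polynomially bounded function whose support meets no deleted gate of level $l'$. Assume that $\Pi_{l'}X=0$, and that $|X|\le C\theta N^2$ and $\Pi_{l'}X^2\le C\theta^2N^3$ w.o.p. Then, up to exponentially small terms,
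\[
|\bb EX(\zeta_l)|\le C\theta\,(N^{3/2}\varrho_l^{1/2}+N^2\varrho_l),\qquad
\bb E|X(\zeta_l)|\le C\theta\,(N^{3/2}+N^2\varrho_l).
\]
\end{lemma}

\begin{proof}
In this proof the operators involve only the remaining gates, and norms are those of $L^2(\nu)$. Let $f_l^2$ be the density of $\zeta_l$, with $f_l\ge0$. Entropy dominates the squared Hellinger distance. Comparing $f_l$ and $f_{l+1}\circ T_\omega$ with the square root of the density of $(\zeta_l,\omega_l)$, we find
\[
2(\kappa_l+\sigma_l)\ge E_\pi\|f_l\circ T_\omega-f_{l+1}\|^2=\<f_l,(1-P_l^2)f_l\>+\|P_lf_l-f_{l+1}\|^2 .
\]
By Lemma \ref{bias}, $\|(1-\Pi_l)f_l\|^2$ and $\|f_{l+1}-f_l\|^2$ are at most $C(\kappa_l+\sigma_l)$. Hence $f_l=g+h$, with $g=\Pi_{l'}f_l$ and $\|h\|^2\le C\varrho_l$. Now
\[
E_\nu[g^2X]=0,\qquad |E_\nu[ghX]|\le\|h\|\,E_\nu[g^2\,\Pi_{l'}X^2]^{1/2}.
\]
The functions $g^2$ and $h^2$ have norm at most $4e^{C_0N}$, so exceptional events may be discarded. In particular $E_\nu[h^2|X|]\le C\theta N^2\|h\|^2$, and the first bound follows. For the second, use $f_l^2\le2g^2+2h^2$ and $E_\nu[g^2|X|]\le E_\nu[g^2\,\Pi_{l'}X^2]^{1/2}$.
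\end{proof}

Fix a non-empty set $A$ and a wire $w$. Let $p_R$ be the uniform probability on the cube $[R,2R)^3$ of $\Gamma$, and for large $R$ let
\begin{equation}\label{phiR}
\phi_R=\xi_A\sum_{\gamma\in\Gamma}p_R(\gamma)\,\xi_{\gamma w}.
\end{equation}

\begin{lemma}\label{multi}
Let $G$ be a weight and $L=\lfloor N^{3/4}\rfloor$, or let $G$ be a smooth weight and $L=\lfloor\delta N\rfloor$, $0<\delta\le1$. Then $\sum_{\gamma\in\Gamma_k}G_\gamma\tau_\gamma(\phi_R-\phi_L)$ is the sum of a bounded number of functions which satisfy the assumptions of Lemma \ref{hel} with $l=s+mk$ and $\theta=R^{-1/2}+\e L$. The constants do not depend on $R$, $L$, $k$. In particular,
\begin{equation}\label{RL}
|M_s(\phi_R-\phi_L;G)|\le C(R^{-1/2}+\e L)+o(1).
\end{equation}
Moreover, $|\sum_{\gamma\in\Gamma_k}G_\gamma\tau_\gamma\phi_L|\le CN$ w.o.p.
\end{lemma}

\begin{proof}
For $R\le R'\le2R$, the difference $p_R-p_{R'}$ is the divergence of a flow in $[R,4R)^3$ bounded by $CR^{-2}$. To see this, change one factor of the product measure at a time. Summing over dyadic scales, $p_R-p_L$ is the divergence of a flow supported in $R\le|\gamma|_\infty\le4L$ and bounded by $C|\gamma|^{-2}$. For each generator $\gamma$ of $\Gamma$, join $w$ to $\gamma w$ by a fixed path of bonds. The sum in the statement then splits into a bounded number of terms
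\[
X=\sum_{\gamma,\gamma'\in\Gamma_k}K_{\gamma\gamma'}U_\gamma V_{\gamma'},\qquad K_{\gamma\gamma'}=G_\gamma\Phi(\gamma'-\gamma).
\]
Here $\Phi$ is a component of the flow, $U_\gamma=\tau_\gamma\xi_A$, and $V_\gamma=\tau_\gamma(\xi_{w_1}-\xi_{w_2})$ for a fixed bond $\{w_1,w_2\}$. We have
\[
\|K\|_{\rm HS}^2\le CN^3/R,\qquad \|K\|_{\rm op}\le C\|\Phi\|_1\le CL .
\]
The $V_{\gamma'}$ are odd under distinct gates of a common level $l'$, with $|l'-l|\le r$. When $K_{\gamma\gamma'}\neq0$, this gate leaves $U_\gamma$ unchanged. Hence $\Pi X=0$, where $\Pi=\Pi_{l'}$. Lemma \ref{hw} gives $|X|\le C\theta N^2$ w.o.p.

Write $U_\gamma=\Pi U_\gamma+U^\circ_\gamma$, and accordingly $X=X_1+X_2$. Recall that $\Pi$ is an average over independent coins. A term $\Pi(U^\circ_{\gamma_1}V_{\gamma_1'}U^\circ_{\gamma_2}V_{\gamma_2'})$ of $\Pi X_2^2$ vanishes unless $(\gamma_2,\gamma_2')$ is within a bounded distance of $(\gamma_1,\gamma_1')$ or of $(\gamma_1',\gamma_1)$. Thus $\Pi X_2^2\le C\|K\|_{\rm HS}^2$. The $V_{\gamma'}$ are orthogonal under $\Pi$, so that w.o.p.
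\[
\Pi X_1^2\le C\sum_{\gamma_1,\gamma_2}(KK^*)_{\gamma_1\gamma_2}\,\Pi U_{\gamma_1}\Pi U_{\gamma_2}\le C\big(\|K\|_{\rm HS}^2+N\|K\|_{\rm op}^2\big).
\]
The last step is Lemma \ref{hw} for the non-negative matrix $KK^*$, whose trace is $\|K\|^2_{\rm HS}$ and whose Hilbert-Schmidt norm is at most $\|K\|_{\rm op}\|K\|_{\rm HS}$. Hence $\Pi X^2\le C\theta^2N^3$ w.o.p.

Inequality \eqref{RL} follows from Lemma \ref{hel}, since $\sum_k\varrho_l\le CN$ and $\sum_k\varrho_l^{1/2}\le CN^{3/2}$ over the relevant $k$. The last claim is Lemma \ref{hw} for $G_\gamma p_L(\gamma'-\gamma)$. This matrix has bounded operator norm, and its squared Hilbert-Schmidt norm is at most $CN^3/L^3\le CN$.
\end{proof}

\begin{proposition}\label{bg}
Fix $\phi\in\mc G$ and $s$. For every weight $G$,
\begin{equation}\label{bg1}
\bb E\Big|\sum_{\gamma\in\Gamma_k}G_\gamma\,\phi[s,\gamma]\Big|\le C(N^{3/2}+N^2\varrho_{s+mk}).
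\end{equation}
There is a finite function $\mf m$, with $\mf m(0+)=0$, such that $\limsup|M_s(\phi;G)|\le\mf m(\delta)$ if each $G^N$ is supported in a time interval of length $\delta N^2$. Both $C$ and $\mf m$ depend on $G$ only through the constants in the definition of a weight.
\end{proposition}

\begin{proof}
By Lemma \ref{alg}, $\phi$ is the sum of an element of $\mc R$ and of a combination of functions \eqref{phiR}, whose coefficients do not depend on $R$. Write $\phi_R=(\phi_R-\phi_L)+\phi_L$, with $L=\lfloor N^{3/4}\rfloor$. A weighted sum over $\Gamma_k$ of translates of an element of $(1-\Pi_{s'})\mc C$ satisfies the assumptions of Lemma \ref{hel} with $\theta=1$, by \eqref{hoef} and the independence of the coins. Lemmas \ref{hel} and \ref{multi} now give \eqref{bg1}. Corollary \ref{c1}(c) and Lemma \ref{multi} give $\limsup|M_s(\phi;G)|\le C_R\sqrt\delta+CR^{-1/2}+C\delta$. Take the infimum over $R$.
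\end{proof}

\section{Proof of the incompressible limit}\label{sec5}

Unless stated otherwise, the horizon is $T+1$. For $\bs f=(f_0,F)\in C_c^\infty(\bb R^3;\bb R^4)$, let
\[
Y_n(\bs f)=\e^2\sum_{x,i}\bs f(\e x)\cdot\bs v_i\,\bar\eta_n(x,i).
\]
The net number of particles carried from $x$ to $x+z^j$ by the exchange $(\gamma,j)$ is $J_j(\gamma)=\psi_j[s_j+1,\gamma]-\psi_j[s_j,\gamma]$. Collisions do not change $Y_n$. Therefore, with $\bs v^j=(1,v^j)$,
\begin{equation}\label{cons}
\begin{split}
Y_{n+1}(\bs f)-Y_n(\bs f)={}&\e^2\sum_{x,i}\{\bs f(\e x)-\bs f(\e x-\e v_i)\}\cdot\bs v_i\,\bar\eta_{n+1}(x,i)\\
&+\e^2\sum_{x,j}\{\bs f(\e x+\e z^j)-\bs f(\e x)\}\cdot\bs v^jJ_j(n,x).
\end{split}
\end{equation}
By \eqref{hoef}, a sum over $|x|\le CN$ of $\bar\eta_n(x,i)$ or of $J_j(n,x)$ with bounded coefficients is $O(N^2)$ w.o.p. This controls all Taylor remainders below. We also have, w.o.p.,
\begin{equation}\label{apr}
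|Y_n(\bs f)|\le C\|\bs f\|_2+o(1),\qquad |Y_{n+1}(\bs f)-Y_n(\bs f)|\le C_{\bs f}\,\e .
\end{equation}

\subsection{Selection of a limit}

\begin{lemma}\label{sel}
Let $E_N$ be admissible. Along a subsequence, there are admissible events $E_N'\subset E_N$ and a non-random weakly continuous path $u:[0,T]\to L^2_\sigma$, with $u(0)=u_0$, such that
\begin{equation}\label{conv}
\sup_{t\le T}|\<u^N_t-u(t),F\>|\to0
\end{equation}
in $\bb P_N[\,\cdot\,|E'_N]$-probability, for every divergence free $F\in C_c^\infty$.
\end{lemma}

\begin{proof}
Take $\bs f=(0,F)$ in \eqref{cons}. The first order terms involve only $W_{\nabla F}$ and the $\psi_j$, which belong to $\mc G$, and the remainder is $O(\e^2)$. Use Proposition \ref{bg}, and use \eqref{apr} for the first $N^{4/5}$ steps. For every admissible conditioning we obtain
\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_{N\to\infty}\sup_{|t-t'|\le\delta}|\bb E\<u^N_t-u^N_{t'},F\>|=0 .
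\end{equation}

Let $\mf F$ be a countable $\bb Q$-vector space of divergence free test fields, dense in $L^2_\sigma$. Enumerate the variables $\<u^N_t,F\>$, for $t$ rational and $F\in\mf F$. By \eqref{apr}, we can confine the first $q$ of them to intervals of length $1/q$, while dividing the probability of $E_N$ by at most a constant $C_q$. A diagonal argument gives admissible events $E_N'\subset E_N$ on which each of these variables converges uniformly to a constant. The limits are linear in $F$ and bounded by $C\|F\|_2$. By \eqref{equi}, they extend to a bounded weakly continuous path $u$. Hoeffding's inequality under $\mu^N$ gives $u(0)=u_0$.

Suppose that \eqref{conv} fails for some $F\in\mf F$. There are $O(N^2)$ time steps. Along a subsequence we can thus find times $t_N\to t$, a number $\delta>0$ and a sign such that $E_N'\cap\{\pm\<u^N_{t_N}-u(t_N),F\>>\delta\}$ is admissible. For this conditioning, \eqref{equi} is violated at $t_N$ and a rational time close to $t$. This proves \eqref{conv} on $\mf F$, and \eqref{apr} extends it to all $F$.
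\end{proof}

Theorem \ref{main} is a consequence of this lemma and of the next result.

\begin{proposition}\label{ler}
Assume that \eqref{conv} holds under an admissible conditioning, for a weakly continuous path $u:[0,T]\to L^2_\sigma$ with $u(0)=u_0$. Then $u$ is a Leray solution.
\end{proposition}

Indeed, if the theorem failed, its events $E_N$ would be admissible along a subsequence. Lemma \ref{sel} and Proposition \ref{ler} would then contradict their definition. In the next three subsections we assume the hypothesis of the proposition.

\subsection{Sound waves}

\begin{lemma}\label{ac}
For every $\bs f=(f_0,F)\in C_c^\infty$,
\[
\e^2\sum_{n\le TN^2}\bb E\,\big|Y_n(\bs f)-24\chi\<u(\e^2n),F\>\big|\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{apr}, \eqref{conv} and the Helmholtz decomposition, we may take $\bs f=(g_0,\nabla g_1)$ with $g_0,g_1\in C_c^\infty$. Solve $\partial_r^2h=\frac12\Delta h$ with $h(0)=-g_1$ and $\partial_rh(0)=g_0$. Let $\bs f(r)=(\partial_rh,-\nabla h)$. By \eqref{mom},
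\[
\sum_i\{(\partial_r+v_i\cdot\nabla)\bs f\cdot\bs v_i\}\,\bar\eta_{(0,i)}\in\mc G
\]
at every point. Fix an integer $r>0$. By \eqref{cons}, $Y_{n+rN}(\bs f)-Y_n(\bs f(-r))$ is, up to $O(\e)$, a finite sum of terms $\e^3\sum_\gamma G_\gamma\phi[s,\gamma]$ with $\phi\in\mc G$. For $n\ge N^{4/5}$ these $G$ are weights, and they meet only the $\Gamma_k$ with $|k-cn|\le CN$. By \eqref{bg1} and $\sum_l\varrho_l\le CN$,
\[
\e^2\sum_{n\le TN^2}\bb E\,|Y_{n+rN}(\bs f)-Y_n(\bs f(-r))|\to0 .
\]
By Huygens' principle there is an integer $r_0$ such that the functions $\bs f(-qr_0)$, $q\ge1$, have disjoint supports. They are bounded in $L^2$, by conservation of energy. Applying \eqref{apr} to all sums $\sum_{q\le Q}\pm\bs f(-qr_0)$ gives $\sum_{q\le Q}|Y_n(\bs f(-qr_0))|\le C\sqrt Q+o(1)$ w.o.p. Averaging over $q$, we get $\limsup\e^2\sum_n\bb E|Y_n(\bs f)|\le CQ^{-1/2}$ for every $Q$.
\end{proof}

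We need the same statement on the tilted surfaces. Let $t_k=\e^2k/c$.

\begin{lemma}\label{til}
Let $\phi\in\mc C$, $G\in C_c^\infty(\bb R^3)$ and $Z_k(\phi)=\e^2\sum_{\gamma\in\Gamma_k}G(\e x)\phi[0,\gamma]$. For every compact interval $I\subset(0,T)$,
\[
\e^2\sum_{k:\,t_k\in I}\bb E\,\Big|Z_k(\phi)-\frac1c\int G(y)\,\mc L_{u(t_k,y)}(\phi)\,dy\Big|\to0 .
\]
\end{lemma}

\begin{proof}
For $\phi\in\mc G$ this follows from \eqref{bg1}. Let $\mc W_0$ be a set of representatives of the $\Gamma$-orbits of wires. The components of $\bs I'=\sum_{w\in\mc W_0}\bs v_w\bar\eta_w$ span a complement of $\mc G$, because $\sum_{\mc W_0}\bs v_w\otimes\bs v_w$ is invertible. We have
\[
Z_k(\bs I')=\e^2\sum_wG(\e x^k(w))\,\bs v_w\,(\zeta_{mk}(w)-\rho),
\]
where $x^k(w)$ is the spatial part of the $\gamma\in\Gamma_k$ such that $w\in\gamma\mc W_0$. The differences $x^{k+1}(w)-x^k(w)$ are bounded. So are the differences $x^k(w)-x^k(w')$, when $w,w'$ belong to a gate with level in $[mk,mk+m)$. Since gates conserve mass and momentum, \eqref{hoef} gives $|Z_{k+1}(\bs I')-Z_k(\bs I')|\le C\e$ w.o.p.

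Let $\vartheta$ be a smooth probability density with compact support, and set
\[
\bar Z_k=\frac1{\delta N}\sum_{k'}\vartheta\Big(\frac{k'-k}{\delta N}\Big)Z_{k'} .
\]
By the above, $\e^2\sum_k\bb E|Z_k(\phi)-\bar Z_k(\phi)|\le C\delta+o(1)$ for every $\phi\in\mc C$. It therefore suffices to prove the claim for $\bar Z_k(\bs\lambda\cdot\bs I)$, with $\delta$ and $\bs\lambda$ fixed. This variable equals
\[
\frac1{\delta N}\sum_nY_n(\bs f_{n,k}),\qquad \bs f_{n,k}(y)=\vartheta\Big(\frac{\e(cn-k)-y_1}\delta\Big)G(y)\,\bs\lambda .
\]
Only times with $|cn-k|\le CN$ contribute, and the $\bs f_{n,k}$ lie in a compact one-parameter family. By \eqref{apr}, Lemma \ref{ac} applies uniformly over this family. We conclude by the weak continuity of $u$, since $(\delta N)^{-1}\sum_n\bs f_{n,k}\to G\bs\lambda/c$ uniformly.
\end{proof}

\subsection{The correction to local equilibrium}\label{ss53}
For $G\in C_c^\infty((0,T)\times\bb R^3)$, let $\mf a_G=\iint G\,\nabla u$, in the sense of distributions. This matrix is traceless. Let $\mc Q_G=\iint G\,\mc Q_{u(t,y)}\,dy\,dt$.

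\begin{lemma}\label{corr}
The cell problem with gradient $\mf a_G$ has a solution $\Psi$, and $M_s(\phi;G)\to\mc Q_G(\phi)+\Psi_s(\phi)$ for all $s$ and all $\phi\in\mc G$.
\end{lemma}

\begin{proof}
Let $\mf p$ be the projection of $\mc C$ onto the span of the components of $\bs I$, with kernel $\mc G$. By Proposition \ref{bg} and Corollary \ref{c1}(c), the limits
\[
\Psi_s(\phi)=\lim\{M_s(\phi;G)-M_0(\mf p\phi;G)\}-\mc Q_G(\phi)
\]
exist along a subsequence, for all $s$ and all $\phi\in\mc C$. We check (C1)--(C4). The convergence of the whole sequence on $\mc G$ then follows from Proposition \ref{cell}.

Neither $\mf p\phi$ nor $\mc Q_G(\phi)$ changes when $P_s$, $\Pi_s$ or $\tau_\gamma$ is applied to $\phi$. Thus (C1) follows from Corollary \ref{c1}(a). A change of variables and a Taylor expansion give, for $\gamma=(n,x)$,
\[
M_{s+mk(\gamma)}(\tau_\gamma\phi;G)-M_s(\phi;G)=-\e M_s(\phi;x\cdot\nabla G)+o(1).
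\]
By Corollary \ref{c1}(c), we may replace $s$ by $0$ on the right. By Lemma \ref{til}, the limit is $-\iint(x\cdot\nabla G)\mc L_u(\phi)=\mc L_{\mf a_Gx}(\phi)$. This is (C2). It implies that $\beta_s$ is $\Gamma$-invariant, and (C3) follows from Corollary \ref{c1}(b).

To prove (C4), fix $A$ and a species. By \eqref{dir}, the function $w\mapsto\Psi_0(A\cup\{w\})$ has a finite Dirichlet sum on the diamond lattice. By the Sobolev inequality in $\bb Z^3$, it differs from a constant by a function in $\ell^6$. It thus has a limit at infinity, which equals $\lim_R\Psi_0(\phi_R)$, with $\phi_R$ as in \eqref{phiR}.

Let $L=\lfloor\delta N\rfloor$, and let $\hat p_\delta$ be the uniform density on $\delta([c,2c]\times[1,2]^2)$. We claim that
\begin{equation}\label{quad}
M_0(\phi_L;G)\to\iiint G(t,y)\,\hat p_\delta(y'-y)\,\mc L_{u(t,y)}(\xi_A)\,\mc L_{u(t,y')}(\xi_w)\,dy'dy\,dt .
\end{equation}
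Approximate the kernel $G(t,y)\hat p_\delta(y'-y)$ in $L^2(dy\,dy')$, uniformly in $t$, by finite sums of products $g(t)g'(y)g''(y')$ of test functions. By Lemma \ref{hw}, an error $\theta$ in the kernel changes the sum over each $\Gamma_k$ by at most $C\theta N+o(N)$ w.o.p. It therefore changes $M_0$ by at most $C\theta+o(1)$. A product kernel contributes $c\,\e^2\sum_kg(t_k)\bb E[Z_k(\xi_A)Z_k(\xi_w)]$, where the two fields are tested against $g'$ and $g''$. Both fields are bounded w.o.p., so Lemma \ref{til} gives \eqref{quad}.

As $\delta\to0$, the right hand side of \eqref{quad} tends to $\iint G\,\mc L_u(\xi_A)\mc L_u(\xi_w)=\mc Q_G(\phi_R)$. Hence \eqref{RL} yields $|\Psi_0(\phi_R)|\le CR^{-1/2}$, which proves (C4).
\end{proof}

We can now show that the cell problem is always solvable. The matrices for which it has a solution form a vector space, which depends only on $\rho$. Apply Lemmas \ref{sel} and \ref{corr} with $E_N$ equal to the whole space, and let $G$ concentrate at $t=0$. By weak continuity, this vector space contains $\int G\,\nabla u_0$ for all $u_0\in L^2_\sigma$ and $G\in C_c^\infty(\bb R^3)$. Given a traceless $\mf a$, choose $u_0(y)=\mf ay$ near the origin. Thus the space contains every traceless matrix, and $D$ is well defined.

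\subsection{The equation and the energy inequality}
Let $(\mf a_q)$ be a basis of the traceless matrices. Take $F$ as in \eqref{weak}, and write $\nabla F=\sum_qG^q\mf a_q$. Sum over $n$ the increments of $Y_n((0,F(\e^2n)))$, expand \eqref{cons} to second order, and take expectations. The second order terms containing $J_j$ vanish in the limit, by Corollary \ref{c1}(c). We obtain
\begin{align*}
o(1)={}&24\chi\iint u\cdot\partial_tF+\sum_qM_0(W_{\mf a_q};G^q)\\
&+\sum_{q,j}(v^j\cdot\mf a_qz^j)\,(M_{s_j+1}-M_{s_j})(\psi_j;G^q)\\
&-\frac\e2\sum_{q,i}(v_i\cdot\mf a_qv_i)\,M_0(\bar\eta_{(0,i)};v_i\cdot\nabla G^q).
\end{align*}
By Lemma \ref{til}, the last line converges to $\frac\chi2\sum_{q,i}(v_i\cdot\mf a_qv_i)(v_i\cdot\mf a_{G^q}v_i)$. Since $\mc Q_u(\bar\eta_w)=\frac12\chi(1-2\rho)(v_w\cdot u)^2$, identity \eqref{mom} gives $\mc Q_u(W_{\mf a})=8\chi(1-2\rho)\,u\cdot\mf au$. By Lemma \ref{corr} and \eqref{visc},
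\[
0=24\chi\iint u\cdot\partial_tF+8\chi(1-2\rho)\iint u\cdot(\nabla F)u-24\chi\sum_qD(\mf a_q,\mf a_{G^q}).
\]
This is \eqref{weak}, with $\nabla u$ understood for the moment as a distribution.

Now fix $0<t\le T$, and take $t$ as the horizon. Let $\mathbf G=\sum_qG^q\mf a_q$, with arbitrary $G^q\in C_c^\infty((0,t)\times\bb R^3)$. Multiply \eqref{bw} by $\e$ and sum over $k$. By Corollary \ref{c1}(a) and Lemma \ref{corr}, the left hand side converges to $\sum_q\<\beta_s(\mf a_{G^q}),(1-P_s^2)[\phi^q]\>$. Use \eqref{vlim}, let $[\phi^q]\to\beta_s(\mf a_q)$ in $\mc H$, and sum over $0\le s<m$. Each level is counted once, so that
\[
\iint\Big\{B(\nabla u,\mathbf G)-\frac12B(\mathbf G,\mathbf G)\Big\}\le\liminf_{N\to\infty}\e\sum_l\sigma_l ,
\]
where $B(\mf a,\mf a')=\sum_{s=0}^{m-1}\<\beta_s(\mf a),(1-P_s^2)\beta_s(\mf a')\>$. By Proposition \ref{cell}, $B$ is a scalar product and $\frac12B(\mf a,\mf a)=24\chi D(\mf a,\mf a)$. Taking the supremum over $\mathbf G$ shows that $\nabla u\in L^2$ and, with \eqref{bal}, that
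\begin{equation}\label{ent}
\limsup_{N\to\infty}\e H_\infty+24\chi\int_0^t\!\!\int D(\nabla u,\nabla u)\le12\chi\|u_0\|_2^2 .
\end{equation}
The entropy inequality, applied to $NY_{\lfloor tN^2\rfloor}((0,F))$ with $F$ divergence free, gives
\[
\liminf_{N\to\infty}\e H_\infty\ge24\chi\<u(t),F\>-12\chi\|F\|_2^2 .
\]
Letting $F\to u(t)$, we obtain \eqref{energy}. This proves Proposition \ref{ler} and Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim is immediate. The second follows from the exponential bound, Markov's inequality and the Borel-Cantelli lemma. For the third, note that \eqref{conv} holds under $\bb P_N$ itself, and hence so does \eqref{ent}. The density $d\mu^N/d\nu$ depends only on the sites $|x|\le N^2$, so deleting the distant gates does not change the law of the gas. Thus $H_\infty=H(\mu^N_t|\nu)$, and the energy equality gives $\limsup\e H(\mu^N_t|\nu)\le12\chi\|u(t)\|_2^2$. By \eqref{conv} and \eqref{hoef}, $\e E_{\mu^N_t}[\log(d\nu^N_t/d\nu)]\to12\chi\|u(t)\|_2^2$. Subtracting concludes the proof.
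\end{proof}

\section{The energy identity for the cell problem}\label{sec6}

Identity \eqref{fd} expresses that a translation preserves the norm of $\mc H$. The difficulty is that the functional to which this must be applied is not known to lie in $\mc H$. We truncate it at high degrees and at large distances, by operations which commute with translations.

In the next three lemmas, $\Theta$ is a $\Gamma$-invariant functional which satisfies (C4) and such that $(1-\Pi_s)\Theta\in\mc H$ for all $s$. Let $\Theta_\ell$ be its part of degree $\ell$. The numbers $\mc E_\ell$ of \eqref{dir} are summable. For distinct wires, let $h_\ell(w,w')=\sum_{A\supset\{w,w'\}}\Theta_\ell(A)^2$.

\begin{lemma}\label{hardy}
We have $h_\ell(w,w')\le C\ell^2\mc E_\ell$, with a universal $C$, and $h_\ell(w,w')\to0$ as $w'\to\infty$.
\end{lemma}

\begin{proof}
In the diamond lattice of $w'$, draw a half-line from $w'$ with a uniformly distributed direction. Choose an infinite self-avoiding path $\mf b_1,\mf b_2,\dots$ from $w'$ which stays within a bounded distance of the half-line and avoids $w$. This is possible because removing a vertex forces only a detour of bounded length. Let $d(\mf b)$ be one plus the distance from $\mf b$ to $w'$. The path contains a given bond $\mf b$ with probability at most $Cd(\mf b)^{-2}$, and $\sum_qd(\mf b_q)^{-3/2}\le C$.

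For $A\supset\{w,w'\}$, let $A_0=A$ and $A_q=A_{q-1}^{\mf b_q}$. For large $q$, the set $A_q$ consists of a fixed set containing $w$ and of one wire which tends to infinity. Hence $\Theta_\ell(A_q)\to0$, and the Schwarz inequality gives
\[
\Theta_\ell(A)^2\le C\sum_qd(\mf b_q)^{3/2}\{\Theta_\ell(A_q)-\Theta_\ell(A_{q-1})\}^2 .
\]
The map $A\mapsto A_{q-1}$ is injective, and $w\in A_{q-1}$. Summing over $A$ and averaging over the path,
\[
h_\ell(w,w')\le C\sum_{\mf b}d(\mf b)^{-1/2}\sum_{A\ni w}\{\Theta_\ell(A^{\mf b})-\Theta_\ell(A)\}^2 .
\]
Both claims follow from \eqref{dir} and dominated convergence.
\end{proof}

Fix a level $s$. Its \emph{cells} are the supports of its gates and the singletons of the remaining wires. A \emph{block} consists of the sets $A$ which meet exactly a given finite family of cells. The operator $\Pi_s$ acts separately on each block. Let $n(A)$ be the number of cells which contain at least two wires of $A$. By Lemma \ref{hardy},
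\begin{equation}\label{cont}
\sum_{A\bmod\Gamma}n(A)\,\Theta_\ell(A)^2\le C\ell^2\mc E_\ell .
\end{equation}
For $0<\delta\le1$, let $K_\delta$ be the multiplication by $e^{-\delta|A|}$.

\begin{lemma}\label{deg}
We have $\|(1-\Pi_s)\Theta_\ell\|\le C\ell$ and $\sup_\delta\|(1-\Pi_s)K_\delta\Theta\|<\infty$.
\end{lemma}

\begin{proof}
Let $\Theta^{(\ell)}$ be the restriction of $\Theta$ to the blocks with $\ell$ cells. Then $\|(1-\Pi_s)\Theta^{(\ell)}\|\le\|(1-\Pi_s)\Theta\|$. The difference $\Theta_\ell-\Theta^{(\ell)}$ is supported on sets with $n(A)\ge1$ and $\ell\le|A|\le4\ell$. By \eqref{cont}, its norm is at most $C\ell$. This proves the first claim.

Let $\Pi_{\mf g}$ be the average over a single gate $\mf g$. Let $f$ be a function of its wires with $\Pi_{\mf g}f=f$, and let $f_{\ge2}$ be its part of degree at least two. Since $1-\Pi_{\mf g}$ annihilates $f$ and the constants,
\[
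(1-\Pi_{\mf g})K_\delta f=(1-\Pi_{\mf g})(K_\delta-e^{-\delta})f_{\ge2}.
\]
The norm of this function is at most $3\delta\|f_{\ge2}\|$. The operator $K_\delta$ is a tensor product over cells, and $1-\Pi_s\le\sum_{\mf g}(1-\Pi_{\mf g})$. Applying this in each block to $\Theta'=\Pi_s\Theta$, we get
\[
\|(1-\Pi_s)K_\delta\Theta'\|^2\le C\delta^2\sum_{A\bmod\Gamma}n(A)\,e^{-2\delta|A|}\,\Theta'(A)^2 .
\]
We have $\Theta-\Theta'\in\mc H$, $n(A)\le|A|$ and $\delta^2\ell^2e^{-2\delta\ell}\le1$. By \eqref{cont}, the right hand side is bounded uniformly in $\delta$. So is $\|K_\delta(\Theta-\Theta')\|$.
\end{proof}

Let $S$ be the translation by $\gamma_*=(0,-e_1)$, that is, $(S\Theta)(\gamma_*A)=\Theta(A)$. Note that $k(\gamma_*)=1$. Suppose that $\Delta\in\mc H$ is given as a finite sum
\begin{equation}\label{form}
\Delta=[\phi]+\sum_s(1-\Pi_s)\Delta_s,\qquad\phi\in\mc C,\quad\Delta_s\in\mc H .
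\end{equation}
We then set $\<\Theta,\Delta\>=\Theta(\phi)+\sum_s\<(1-\Pi_s)\Theta,\Delta_s\>$. For $\Theta\in\mc H$ this is the scalar product.

\begin{lemma}\label{flux}
If $\Delta=S\Theta-\Theta$ has the form \eqref{form}, then $2\<\Theta,\Delta\>+\|\Delta\|^2=0$.
\end{lemma}

\begin{proof}
Let $\Delta^\ell$ be the part of degree $\ell$ of $\Delta$. It suffices to prove that
\begin{equation}\label{fl}
2\<\Theta_\ell,\Delta\>+\|\Delta^\ell\|^2=0 .
\end{equation}
Indeed, by the first bound of Lemma \ref{deg} we may multiply by $e^{-\delta\ell}$ and sum, which gives $2\<K_\delta\Theta,\Delta\>+\<K_\delta\Delta,\Delta\>=0$. By the second bound, $(1-\Pi_s)K_\delta\Theta\to(1-\Pi_s)\Theta$ weakly as $\delta\to0$.

For $\ell=1$, \eqref{fl} holds because $\Theta_1\in\mc H$. Fix $\ell\ge2$. Represent $\Theta_\ell$ and $\Delta^\ell$ by symmetric functions $U$ and $\hat\Delta$ of $\ell$-tuples of wires, which vanish when two wires coincide. For $\Gamma$-invariant functions of tuples, the squared norm is the sum of squares over $\Gamma$-orbits, divided by $\ell!$. The group $\Gamma^\ell$ acts on tuples coordinate by coordinate, and this action commutes with $S$.

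For $\tau\in\Gamma^\ell$, the function $(1-\tau)U$ has finite norm. To check this, let $\tau$ move one wire by a generator of $\Gamma$, along a path of bonds of bounded length. The tuples with no other wire on the path are controlled by \eqref{dir}, and the other ones by Lemma \ref{hardy}. Since $SU=U+\hat\Delta$, it follows that $\|(1-\tau)(U+\hat\Delta)\|=\|(1-\tau)U\|$. Let $\mc A_R$ be the average of the translations $\tau\in[-R,R]^{3\ell}$. Expanding the squares and averaging over $\tau$,
\begin{equation}\label{fl2}
2\<(1-\mc A_R)U,\hat\Delta\>+\<(1-\mc A_R)\hat\Delta,\hat\Delta\>=0 .
\end{equation}
As $\ell\ge2$, no non-zero function of finite norm is invariant under $\Gamma^\ell$. By the mean ergodic theorem, $\mc A_R\to0$ strongly on functions of finite norm.

For a symmetric function $V$, let $V^\circ$ be the functional obtained by restricting $V$ to tuples of distinct wires. To deduce \eqref{fl} from \eqref{fl2}, it remains to show that $\mc A_RU\to0$ pointwise and that $\|(1-\Pi_s)(\mc A_RU)^\circ\|\to0$ for each $s$. Let $\mathbf 1_c$ be the indicator of the tuples with two coordinates in the same cell of level $s$. By Lemma \ref{hardy}, $\|\mathbf 1_cU\|<\infty$. By Jensen's inequality and the decay of $h_\ell$, both $\mc A_RU\to0$ pointwise and $\|\mathbf 1_c\mc A_RU\|\to0$.

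Let $\Pi^{(1)}$ be the compression of $\Pi_s$ to degree one, and let $\mc B=\{1-(\Pi^{(1)})^{\otimes\ell}\}^{1/2}$. This contraction acts separately on each product of cells and commutes with $\Gamma^\ell$. On sets of size $\ell$ with $n(A)=0$, the compression of $\Pi_s$ is $(\Pi^{(1)})^{\otimes\ell}$. Hence $\|(1-\Pi_s)V^\circ\|=\|\mc BV\|$ when $\mathbf 1_cV=0$. In general, these two norms differ by at most $2\|\mathbf 1_cV\|$. By Lemma \ref{deg}, $\mc BU$ has finite norm. Therefore
\[
\|(1-\Pi_s)(\mc A_RU)^\circ\|\le\|\mc A_R\mc BU\|+2\|\mathbf 1_c\mc A_RU\|\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
Let $x(w)$ be the position of the wire $w$ at the last time $n$ with $k_n\le0$. By \eqref{lev}, this is the time at which the gates with level in $[0,m)$ act on $w$. Define
\[
\Lambda(\phi)=\sum_w(v_w\cdot\mf a\,x(w))\,E_\nu[\bar\eta_w\phi],\qquad\Theta=\Psi_0-\Lambda .
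\]
For $\gamma=(n,x)\in\Gamma$ we have $x(\gamma w)=x(w)+x$. By (C2), $\Theta$ is $\Gamma$-invariant. The functional $d_s=(1-\Pi_s)\Lambda$ is $\Gamma$-invariant and supported on subsets of cells, so it belongs to $\mc H$. Thus $\Theta$ satisfies the assumptions of this section.

Let $g=[W_{\mf a}]$. By (C2), $\Psi_m=S\Psi_0-\mc L_{\mf ae_1}$. The functional $S\Lambda-\mc L_{\mf ae_1}$ is defined as $\Lambda$ is, with the last time such that $k_n\le1$. The two positions differ only for the wires which pass through $\Gamma_1$, and then by $v_w$. Hence $\Psi_m=\Lambda+S(\Theta+g)$. On the other hand, $\Psi_m=\Psi_0+\Sigma$, where $\Sigma=\sum_{s=0}^{m-1}\Delta_s$ and $\Delta_s=\Psi_{s+1}-\Psi_s=(P_s-1)\beta_s$. Therefore
\[
S(\Theta+g)=\Theta+\Sigma .
\]
This identity gives $\<\Theta,Sg\>=\<\Theta,g\>+\|g\|^2-\<\Sigma,Sg\>$. Lemma \ref{flux}, with $\Delta=\Sigma-Sg$, then reads
\begin{equation}\label{id}
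2\<\Theta,\Sigma\>+\|\Sigma\|^2=2\<\Theta,g\>+\|g\|^2 .
\end{equation}
Since $\beta_s-d_s=(1-\Pi_s)(\Theta+\sum_{0\le r<s}\Delta_r)$, the left hand side equals
\[
\sum_{s=0}^{m-1}\big\{2\<\beta_s-d_s,\Delta_s\>+\|\Delta_s\|^2\big\}=-\sum_{s=0}^{m-1}\big\{\<\beta_s,(1-P_s^2)\beta_s\>+2\<d_s,\Delta_s\>\big\}.
\]
The gates of level $j\in[0,m)$ have type $j$. For a collision, $d_j=0$ by conservation of momentum. For an exchange, $d_j=(v^j\cdot\mf az^j)[\tau_\gamma\psi_j]$ with $k(\gamma)=-j$, and (C2) gives
\[
\<d_j,\Delta_j\>=(v^j\cdot\mf az^j)\,(\Psi_{s_j+1}-\Psi_{s_j})(\psi_j).
\]
Finally, $\<\Theta,g\>=\Psi_0(W_{\mf a})$ because $x((0,i))=0$, and $\|g\|^2=\chi\sum_i(v_i\cdot\mf av_i)^2$. Thus \eqref{id} is exactly \eqref{fd}.

Suppose that the two sides of \eqref{fd} vanish. By Lemma \ref{bias}, $\beta_s=0$ for $0\le s<m$, and by (C2) for all $s$. Then $\Psi_s=\Psi_0$ for all $s$, and this functional vanishes on $\mc R$. By Lemma \ref{alg}(a) and (C4), it is supported on singletons. By Lemma \ref{alg}(b), it equals some $\mc L_{\bs\lambda}$. In particular it vanishes on $\mc G$, and (C2) forces $\mf a=0$. This proves positivity. The difference of two solutions has gradient zero, so the same argument proves uniqueness.
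\end{proof}

\section{Concentration estimates}\label{sec7}

The first lemma is a Hanson-Wright inequality for local functions. The proof follows \cite{rv}.

\begin{lemma}\label{hw}
Let $\phi,\phi'\in\mc C$. There is an $r$ such that, uniformly over finitely supported matrices $K$ on $\Gamma_k\times\Gamma_k$, w.o.p.
\[
\Big|\sum_{\gamma,\gamma'} K_{\gamma\gamma'}\,\tau_\gamma\phi\,\tau_{\gamma'}\phi'\Big|\le C\Big(\sum_{|\gamma-\gamma'|_\infty\le r}|K_{\gamma\gamma'}|+\sqrt N\,\|K\|_{\rm HS}+N\|K\|_{\rm op}\Big).
\]
\end{lemma}

\begin{proof}
Split the sum according to the classes of $\gamma$ and $\gamma'$ modulo $r$. Passing to a submatrix does not increase the norms. Write $\gamma=\alpha+rq$ and $\gamma'=\alpha'+rq'$, with $|\alpha-\alpha'|_\infty\le r/2$. For large $r$, the pairs $(U_q,V_q)=(\tau_{\alpha+rq}\phi,\tau_{\alpha'+rq}\phi')$ are independent, bounded and centered. The terms with $q=q'$ are bounded by the first sum.

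The sum $X$ of the other terms is the average of $4\sum_{q\in I,q'\notin I}K_{qq'}U_qV_{q'}$ over a uniformly chosen set $I$. By Jensen's inequality, it suffices to bound the exponential moment for fixed $I$. Hoeffding's lemma, used twice, replaces the $U_q$ and the $V_{q'}$ by independent centered Gaussian variables of bounded variance. The singular value decomposition then gives $E_\nu e^{\theta X}\le\exp(C\theta^2\|K\|^2_{\rm HS})$ for $|\theta|\le1/(C\|K\|_{\rm op})$. Chebyshev's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{var}
In the notation of Lemma \ref{dv}, let $V=P_lX^2-(P_lX)^2$. Then $|V-\mc V_k|\le CN^{11/4}$ w.o.p., and $E_\pi|X\circ T_\omega-P_lX|^3\le CV^{3/2}$.
\end{lemma}

\begin{proof}
Expand $X(T_\omega\zeta)=\sum_BZ_B(\zeta)\prod_{\alpha\in B}(-1)^{\omega(\alpha)}$, where $B$ runs over sets of catalyst bits. Each term $\tau_\gamma\phi^q$ of $X$ involves a bounded number of bits, so the expansion has bounded degree. The second claim is then Bonami's inequality: $\|f\|_4\le3^{d/2}\|f\|_2$ for a polynomial $f$ of degree $d$ in independent signs \cite[Chapter 9]{od}.

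We have $V=\sum_{B\ne\emptyset}Z_B^2$ and $E_\nu V=\mc V_k$. The contribution of each $\gamma$ to $Z_B$ is a bounded local function. It is centered, because $T_\omega$ preserves $\nu$ for every $\omega$. By \eqref{trig}, each bit is read along a line of $\Gamma_k$, and the lines of the bits $a$ and of the bits $b$ have different directions.

If $B$ contains bits of both kinds, only boundedly many $\gamma$ contribute to $Z_B$. These $Z_B^2$ are $O(N^3)$ bounded variables, which split into a bounded number of independent families. By Hoeffding's inequality, their sum deviates from its mean by $N^{11/4}$ with probability at most $Ce^{-N^{5/2}/C}$.

If $B$ contains bits of one kind, $Z_B$ is a sum of $O(N)$ centered local functions located near a line. Thus $Z_B/\sqrt N$ is sub-Gaussian, uniformly in $B$ and $N$. There are $O(N^2)$ such variables, and they too split into a bounded number of independent families. By Bernstein's inequality, $\sum_BZ_B^2/N$ deviates from its mean by $N^{7/4}$ with probability at most $Ce^{-N^{3/2}/C}$.
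\end{proof}

\begin{thebibliography}{99}

\bibitem{bl} J. Beltr\'an, C. Landim, A lattice gas model for the incompressible Navier-Stokes equation, arXiv:math/0611721.

\bibitem{bk} J. Bricmont, A. Kupiainen, Diffusion in energy conserving coupled maps, arXiv:1102.3831.

\bibitem{bs} L. A. Bunimovich, Ya. G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, Comm. Math. Phys. 78 (1981).

\bibitem{clo} G. Canestrari, C. Liverani, S. Olla, Heat equation from a deterministic dynamics, arXiv:2310.13338.

\bibitem{dhm} Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{dg} B. Desjardins, E. Grenier, Low Mach number limit of viscous compressible flows in the whole space, Proc. R. Soc. Lond. A 455 (1999).

\bibitem{dlf} D. d'Humi\`eres, P. Lallemand, U. Frisch, Lattice gas models for 3D hydrodynamics, Europhys. Lett. 2 (1986).

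\bibitem{emy} R. Esposito, R. Marra, H.-T. Yau, Navier-Stokes equations for stochastic particle systems on the lattice, Comm. Math. Phys. 182 (1996).

\bibitem{fhp} U. Frisch, B. Hasslacher, Y. Pomeau, Lattice-gas automata for the Navier-Stokes equation, Phys. Rev. Lett. 56 (1986).

\bibitem{hpp} J. Hardy, Y. Pomeau, O. de Pazzis, Time evolution of a two-dimensional model system I, J. Math. Phys. 14 (1973).

\bibitem{jm} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{ly} C. Landim, H.-T. Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes, Probab. Theory Related Fields 108 (1997).

\bibitem{le} R. Lefevere, Macroscopic diffusion from a Hamilton-like dynamics, J. Stat. Phys. 151 (2013).

\bibitem{mtx1} P. van Meurs, K. Tsunoda, L. Xu, Incompressible limit for weakly asymmetric simple exclusion processes coupled through collision, arXiv:2402.10375.

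\bibitem{mtx2} P. van Meurs, K. Tsunoda, L. Xu, Derivation of the incompressible Navier-Stokes equations from a weakly asymmetric lattice gas, arXiv:2612.30269.

\bibitem{nn} J. Naor, M. Naor, Small-bias probability spaces: efficient constructions and applications, SIAM J. Comput. 22 (1993).

\bibitem{od} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{ps} M. Pulvirenti, S. Simonella, Some considerations on the fluid-dynamical limit of particle systems, arXiv:2609.18550.

\bibitem{qy} J. Quastel, H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier-Stokes equations, Ann. of Math. 148 (1998).

\bibitem{rv} M. Rudelson, R. Vershynin, Hanson-Wright inequality and sub-gaussian concentration, Electron. Commun. Probab. 18 (2013).

\bibitem{svy} S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, Comm. Pure Appl. Math. 53 (2000).

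\bibitem{tm} T. Toffoli, N. Margolus, \emph{Cellular Automata Machines}, MIT Press, 1987.

\end{thebibliography}

\end{document}
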